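\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\Gamma}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\SLZ}{\operatorname{SL}_2(\ZZ)}

\begin{document}

\title[Noncongruence subgroups of small genus]{On modular forms for
noncongruence subgroups of $\SLZ$ of small genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, among the subgroups of $\SLZ$ of a given genus, the
exponential rate of growth of the denominators of modular functions
tends to infinity with the index at most cusps. This extends
Rademacher's finiteness conjecture from congruence subgroups to
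subgroups with any prescribed rate. We also show that in each genus the
congruence property is decided by the Fourier coefficients up to a power
of $q$ which depends on neither the index nor the level.
\end{abstract}

\maketitle

\section{Introduction}

Most subgroups of finite index in $\SLZ$ are noncongruence, and one would
like to recognize them from their modular forms. Atkin and
Swinnerton-Dyer \cite{ASD71} observed that the coefficients of
noncongruence forms tend to have unbounded denominators. Kurth and Long
\cite{KL08,KL09} proved this for several families of character groups.
The general case is due to Calegari, Dimitrov and Tang
\cite[Theorem 1.0.1 and Remark 6.3.1]{CDT25}:
\begin{quote}
\textbf{(UBD)} \emph{A modular form for a finite index subgroup,
holomorphic on the upper half plane and meromorphic at the cusps, whose
coefficients lie in a number field and have bounded denominators, is a
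form for a congruence subgroup.}
\end{quote}
This does not say how large the denominators are, or how far one has to
expand before meeting one. We study both questions in terms of the index
and the genus.

All subgroups below have finite index and contain $-1$, and
$q=e^{2\pi i\tau}$. By a \emph{modular function} we mean one that is
holomorphic on the upper half plane, meromorphic at the cusps, and has
algebraic Fourier coefficients. Its expansions at all cusps are then
defined over a number field $F$. For a place $v$ of $F$ let $|\cdot|_v$
extend the usual absolute value of $\QQ_v$, and put
$n_v=[F_v:\QQ_v]/[F:\QQ]$. The \emph{rate} of the denominators of
$f=\sum_x a(x)q^x$ is
\[
 \delta(f)=\sum_{v\nmid\infty}n_v\limsup_{x\to\infty}
 \frac{\log^+|a(x)|_v}{x}.
\]
If $M$ is a positive integer and the numbers $M^{\lceil x\rceil}a(x)$ have
bounded denominators, then $\delta(f)\le\log M$. In particular
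$\delta(f)=0$ when $f$ is congruence \cite[Theorem 3.52]{Shi71}. Guo
\cite{Guo26} recently refined the proof of (UBD) to obtain
$\delta(f)\gg_\epsilon N^{-2-\epsilon}$ for noncongruence $f$ of Wohlfahrt
level $N$. That bound tends to zero with growing level. Our first result
is a bound which tends to infinity with the index when the genus is fixed.

\begin{theorem}\label{thm:main}
Let $f$ be a modular function whose stabilizer $\G$ in $\SLZ$ has index
$n$ and genus $g$. Let $0<\theta\le1$ and $\delta_0\ge0$. If
$\delta(f|_\gamma)\le\delta_0$ for at least $\theta n$ of the $n$ cosets
$\G\gamma$, then
\[
 n\le(g+2)\log(g+2)\,
 \exp\left(\frac{350(\delta_0+2\pi)}{\theta^2}\right).
\]
\end{theorem}

\begin{cor}\label{cor:finite}
Fix $g$ and $M$. Only finitely many subgroups of genus $g$ are the
stabilizer of a modular function whose expansions at all cusps acquire
bounded denominators when the coefficient of $q^x$ is multiplied by
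$M^{\lceil x\rceil}$. More precisely, the index of such a subgroup is
$O_g(M^{350})$.
\end{cor}

The case $M=1$ gives Rademacher's conjecture that there are only finitely
many congruence subgroups of each genus. This was proved by Dennin
\cite{Den75} and extended by Thompson \cite{Tho80}, and Zograf
\cite{Zog91} deduced the bound $n<128(g+1)$ from Selberg's estimate for
the first eigenvalue. These arguments need the group to be congruence.
The proof of Theorem \ref{thm:main} uses neither them nor (UBD). The
polynomial dependence on $M$ is the true one: if $\lambda$ is Legendre's
function, then $\lambda^{1/N}$ is a Hauptmodul for a subgroup of index
$6N$, and one can take $M=N^4$.

We turn to the second question. At a cusp $c$ of width $w_c$ we use the
parameter $z_c=q^{1/w_c}$. A \emph{N\'eron differential} on the modular
curve $X_\G$ is a section of the relative dualizing sheaf of a semistable
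model over the integers of a number field; in genus zero only $0$ is one.
We say that $\G$ satisfies the \textbf{condition (INT$_K$)} if:
\begin{quote}
\begin{enumerate}
\item[(a)] \emph{whenever a modular function for $\G$ is $O(q^{-1})$ at
every cusp and all its coefficients of negative exponent, at all cusps,
are algebraic integers, so are all its coefficients of $q^x$ with
$0<x\le K$;}
\item[(b)] \emph{in the expansion $\sum_{m\ge1}b_mz_c^m\,dz_c/z_c$ of any
N\'eron differential at any cusp, $b_1,\dots,b_{w_c}$ are algebraic
integers.}
\end{enumerate}
\end{quote}

\begin{theorem}\label{thm:main2}
For every $g$ there is a constant $K(g)$ such that a subgroup of genus $g$
is congruence if and only if it satisfies \textup{(INT$_{K(g)}$)}.
\end{theorem}

The introduction of \cite{KL09} proposes to identify congruence subgroups
of genus zero from the coefficients of their Hauptmoduln. The next theorem
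says that a fixed truncation suffices. For $\G$ of genus zero let $t_c$ be
the Hauptmodul with expansion $z_c^{-1}+O(z_c)$ at $c$.

\begin{theorem}\label{thm:main3}
There is an absolute constant $K_0$ such that a subgroup of genus zero is
congruence if and only if, for every $t_c$ and at every cusp, the
coefficients of $q^x$ with $x\le K_0$ are algebraic integers.
\end{theorem}

Finally we return to character groups. As in \cite{KL09}, a subgroup of
$\G^0$ is a character group of \emph{type II(A)} if it is the preimage of
a finite index subgroup of $H_1(X_{\G^0},\ZZ)$. For $\G^0$ congruence of
genus one, \cite[Theorem 2]{KL09} shows that the denominators are
unbounded, provided $X_{\G^0}$ has no complex multiplication and the index
avoids finitely many primes. Here we obtain a rate, at the single cusp
$\infty$ and without these hypotheses.

\begin{cor}\label{cor:char}
Let $\G^0$ be a congruence subgroup of genus one and index $n_0$, and let
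$\G$ be a type II(A) character group of index $N$ in $\G^0$. If $f$ is a
modular function whose stabilizer in $\G^0$ is $\G$, then
\[
 \delta(f)\ge\frac{\log N}{350\,n_0^2}-2\pi .
\]
\end{cor}

The proofs compare the principal parts of a modular function with its
other coefficients, at every place of $F$. At the infinite places this is
Gronwall's area theorem \cite{Gro14}, in which the $m$th coefficient has
weight $\sqrt m$. At the finite places there is no such weight. The product
formula then forces many coefficients to vanish, and when the index is
large this yields an impossibly good rational approximation to $j(q)$. The
area theorem was combined with integrality by Friedman \cite{Fri46} and,
for Hauptmoduln, by Cummins and Gannon \cite{CG97}. Our comparison of
heights is a slope inequality in the sense of Bost \cite{Bos96}, and the
genus enters through his lower bound for the Faltings height.

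We have not optimized the constants. We do not know whether the factor
$\log(g+2)$ can be removed, whether a single cusp suffices in Corollary
\ref{cor:finite}, or whether $K(g)$ can be taken independent of $g$. The
value of $K(g)$ depends on a finite list of groups, and we do not compute
it. The appendix contains the proof of an elementary fact about $p$-adic
discs around the cusps.

\section{Expansions at the cusps, at every place}\label{sec:local}

Fix $\G$ of index $n$ and genus $g$, and put $X=X_\G$. The polar divisor of
$j$ is $D=\sum_cw_c\,c$, of degree $n$. The covering $j:X\to\PP^1$ is
branched only over $0,1728,\infty$, so it is defined over
$\overline\QQ$. So is the formal parameter $z_c$, being a power series with
rational coefficients in a $w_c$th root of $1/j$. Hence the modular
functions for $\G$ are the functions on $X$ which are defined over
$\overline\QQ$ and regular outside the cusps.

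Choose a number field $F$ over which $X$, $j$, the cusps, the $z_c$ and any
given modular functions are defined. If $g\ge1$ we also take $F$ so large
that $X$ has a regular projective model $\XX$ over $\OO_F$ whose fibres are
reduced, with smooth components crossing transversally
\cite[Chapter 10]{Liu02}. Let $\Omega=H^0(\XX,\omega_{\XX/\OO_F})$ be the
lattice of N\'eron differentials, with $\Omega=0$ if $g=0$. Let $\RR$ be
the ring of modular functions for $\G$ defined over $F$. For $u\in\RR$ and
a holomorphic differential $\omega$ we write the expansions at $c$ as
\[
 u_c=\sum_m a_{c,m}(u)z_c^m,\qquad
 \omega_c=\sum_{m\ge1}b_{c,m}(\omega)z_c^m\,\frac{dz_c}{z_c}.
\]

For $v$ infinite put $r_{c,v}=e^{-2\pi/w_c}$. For $v$ finite let
$r_{c,v}(u)$ be the largest $r\le1$ such that $u_c$ converges on
$0<|z_c|_v<r$, and put $r_{c,v}=\inf_{u\in\RR}r_{c,v}(u)$. Finally let
\[
 \delta_c(\G)=-w_c\sum_{v\nmid\infty}n_v\log r_{c,v}.
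\]

\begin{lemma}\label{lem:radius}
If $u_1,\dots,u_e\in\RR$ generate $F(X)$ over $F(j)$, then
$r_{c,v}=\min_ir_{c,v}(u_i)$ for all finite $v$. These numbers are
positive, and equal to $1$ for almost all $v$. If $f$ has stabilizer $\G$
and $c=\gamma\infty$, then $\delta_c(\G)=\delta(f|_\gamma)$.
\end{lemma}

\begin{proof}
Each $(u_i)_c$ is an algebraic Laurent series in
$j^{-1/w_c}\in z_c\ZZ[[z_c/w_c^2]]$. By Eisenstein's theorem
\cite[Section 11.4]{BG06}, $r_{c,v}(u_i)$ is positive, and is $1$ for
almost all $v$. Let $0<r'<\min_ir_{c,v}(u_i)$ and let $B$ be the ring of
power series in $z_c$ over $F_v$ whose terms tend to zero at radius $r'$.
It is a principal ideal domain. Any $u\in\RR$ is integral over $F[j]$. So
$u_c$ times a large power of $z_c$ is integral over $B$ and lies in its
fraction field, hence lies in $B$. This proves the formula for $r_{c,v}$.
If $f$ has stabilizer $\G$, it has $n$ distinct conjugates over $F(j)$ and
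therefore generates $F(X)$. The last claim now follows from the
Cauchy--Hadamard formula.
\end{proof}

At every place $v$,
\begin{equation}\label{eq:discs}
\text{the discs $|z_c|_v<r_{c,v}$ are embedded in $X$ and pairwise
disjoint.}
\end{equation}
For finite $v$ this is proved in the appendix. For an embedding
$\sigma:F\to\CC$, the conjugate covering $X^\sigma\to\PP^1$ has the same
ramification indices as $X\to\PP^1$. So it is the modular curve of another
subgroup, and $z_c^\sigma$ is its usual parameter up to a root of unity.
Then \eqref{eq:discs} expresses the fact that the half plane
$\operatorname{Im}\tau>1$ is disjoint from its image under any element of
$\SLZ$ not fixing $\infty$.

\begin{lemma}[Area theorem]\label{lem:area}
Let $u\in\RR\otimes_FF_v$. If $v$ is infinite, then
\[
 \sum_c\sum_{m\ge1}m|a_{c,m}(u)|_v^2\,r_{c,v}^{2m}\le
 \sum_c\sum_{m\ge1}m|a_{c,-m}(u)|_v^2\,r_{c,v}^{-2m}.
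\]
If $v$ is finite, then for every cusp $c$ and every $m\ge1$,
\begin{equation}\label{eq:area}
 |a_{c,m}(u)|_v\,r_{c,v}^{m}\le
 \max_{c',\,m'\ge1}|a_{c',-m'}(u)|_v\,r_{c',v}^{-m'}.
\end{equation}
\end{lemma}

\begin{proof}
It is enough to prove the inequalities for arbitrary smaller radii $r'_c$.
We write $a_{c,m}$ for $a_{c,m}(u)$.

Let $v$ be infinite and let $Y$ be the complement of the discs
$|z_c|<r'_c$. By \eqref{eq:discs} and Stokes' theorem,
\[
 0\le\frac{i}{2\pi}\int_Ydu\wedge d\bar u
 =-\sum_c\sum_{m\in\ZZ}m|a_{c,m}|^2(r'_c)^{2m}.
\]

Let $v$ be finite and let $P$ be the maximum of the numbers
$|a_{c,-m}|_v(r'_c)^{-m}$ with $m\ge1$. Suppose that
$Q=|a_{c_0,m_0}|_v(r'_{c_0})^{m_0}>P$ for some $c_0$ and some $m_0\ge1$.
The field $\CC_v$ has dense value group and infinite residue field, so
there is $b\in\CC_v$ with
\[
 |b-a_{c_0,0}|_v<Q,\qquad |b-a_{c,0}|_v>P\quad\text{for all }c.
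\]
Let $k_c$ be the largest exponent among the terms of $u_c-b$ of maximal
size at radius $r'_c$. Then $k_c\ge0$ for all $c$, and $k_{c_0}>0$. By the
theory of Newton polygons, $k_c$ is the number of zeros minus the number of
poles of $u_c-b$ in $|z_c|_v\le r'_c$. These discs contain all the poles of
$u-b$, so \eqref{eq:discs} gives $\sum_ck_c\le0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:diff}
If $v$ is infinite and $\omega$ is a holomorphic differential on the
corresponding Riemann surface $X_v$, then
\[
 \sum_c\sum_{m\ge1}\frac1m|b_{c,m}(\omega)|_v^2\,r_{c,v}^{2m}\le
 \|\omega\|_v^2:=\frac{i}{2\pi}\int_{X_v}\omega\wedge\bar\omega .
\]
If $v$ is finite and $\omega\in\Omega$, then for all $c$ and $m\ge1$,
\begin{equation}\label{eq:diff}
 |b_{c,m}(\omega)|_v\,r_{c,v}^m\le1 .
\end{equation}
\end{lemma}

\begin{proof}
For infinite $v$ the left side is the same integral taken only over the
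discs \eqref{eq:discs}.

Let $v$ be finite and $0<r'<r_{c,v}$. The Gauss norm
$\|\sum a_mz_c^m\|=\max|a_m|_v(r')^m$ is multiplicative on the Laurent
series with finite principal part whose terms tend to zero at radius $r'$.
It extends to their fraction field, which contains $F(X)$, and it is not
increased by $\partial=z_c\,d/dz_c$. Since $\XX$ is proper, the resulting
valuation of $F(X)$ has a centre $x$ in the fibre above $v$, and the
elements of $\OO_{\XX,x}$ have norm at most $1$. At $x$ the dualizing sheaf
is generated by $dy$ for some $y\in\OO_{\XX,x}$ if $x$ is a smooth point of
the fibre. It is generated by $dy/y$, with $y$ a local equation of one
branch, if $x$ is a node. Hence $\omega_c/(dz_c/z_c)$ equals
$\varphi\,\partial y$ or $\varphi\,\partial y/y$ with
$\varphi\in\OO_{\XX,x}$, and has norm at most $1$. Now let $r'$ tend to
$r_{c,v}$.
\end{proof}

For finite $v$ give $\Omega\otimes F_v$ the norm defined by the lattice
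$\Omega$. If $\omega_1,\dots,\omega_g$ is a basis of $\Omega\otimes F$, then
$-\sum_vn_v\log\|\omega_1\wedge\dots\wedge\omega_g\|_v$ is the stable
Faltings height of the Jacobian of $X$, normalized as in \cite{GR14}. By a
theorem of Bost \cite[Corollaire 8.4]{GR14}, this height is at least
$-\frac g2\log2\pi$ for every abelian variety of dimension $g$ over a number
field. Therefore
\begin{equation}\label{eq:bost}
 \sum_vn_v\log\|\omega_1\wedge\dots\wedge\omega_g\|_v\le g.
\end{equation}

Only finitely many coefficients will matter. In order to prove Theorems
\ref{thm:main} and \ref{thm:main2} together, we now allow other radii at
the finite places. Let $K\ge1$. A family $(r_{c,v})$ is
\emph{$K$-admissible} if
\begin{enumerate}
\item $r_{c,v}=e^{-2\pi/w_c}$ for infinite $v$, $0<r_{c,v}\le1$ for finite
$v$, and $r_{c,v}=1$ for almost all $v$;
\item for finite $v$, \eqref{eq:area} holds whenever
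$u\in H^0(X,\OO(D))\otimes F_v$ and $1\le m\le Kw_c$;
\item for finite $v$, \eqref{eq:diff} holds whenever $\omega\in\Omega$ and
$1\le m\le w_c$.
\end{enumerate}
For such a family we put
\[
 \Lambda_c=-w_c\sum_vn_v\log r_{c,v}\ \ge2\pi .
\]
By the three lemmas, the radii defined before Lemma \ref{lem:radius} are
$K$-admissible for every $K$, and for them $\Lambda_c=2\pi+\delta_c(\G)$.

\section{Heights of spaces of modular functions}\label{sec:height}

Let $E$ be a finite set with weights $\mu_v(i)>0$ for $i\in E$, equal to
$1$ for almost all $v$. Put $\mu(i)=\sum_vn_v\log\mu_v(i)$. The norm of
$(x_i)\in F_v^E$ is $(\sum_i\mu_v(i)^2|x_i|_v^2)^{1/2}$ for infinite $v$,
and $\max_i\mu_v(i)|x_i|_v$ for finite $v$. The exterior powers are normed
in the same way, the coordinate indexed by $E'\subset E$ having weight
$\prod_{i\in E'}\mu_v(i)$. The \emph{height} of a subspace $V\subset F^E$
with basis $e_1,\dots,e_k$ is
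\[
 h_\mu(V)=\sum_vn_v\log\|e_1\wedge\dots\wedge e_k\|_v .
\]
By the product formula it does not depend on the basis. The zero subspace
has height $0$ and one Pl\"ucker coordinate, indexed by the empty set. We
recall three standard properties (cf.\ \cite[Section 2.8]{BG06} and
\cite{Bos96}).

\begin{lemma}\label{lem:height}
\begin{enumerate}
\item If the nonzero Pl\"ucker coordinates of $V$ are indexed by
$E_1,\dots,E_\nu$, then
$h_\mu(V)\ge\frac12\log\nu+\min_l\sum_{i\in E_l}\mu(i)$.
\item For the annihilator $V^\perp$ under the standard pairing,
$h_\mu(V^\perp)=h_{1/\mu}(V)+\sum_{i\in E}\mu(i)$.
\item Let $E'$ be a finite set with weights $\mu'$. If a linear map
$T:V\to F^{E'}$ does not increase norms at any place, then
$h_\mu(V)\ge h_\mu(\ker T)+h_{\mu'}(T(V))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At each place $\|e_1\wedge\dots\wedge e_k\|_v$ is at least the
geometric mean of the weighted absolute values of the $\nu$ nonzero
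coordinates. At an infinite place it is at least $\sqrt\nu$ times this
mean. Sum the logarithms over $v$, using $\sum_{v\mid\infty}n_v=1$ and the
product formula.

(2) Up to signs and a common factor, the coordinate of $V^\perp$ indexed by
a subset is the coordinate of $V$ indexed by its complement.

(3) Take a basis of $V\otimes F_v$ whose first $l$ vectors form a basis of
the kernel. The ratio
\[
 \frac{\|e_1\wedge\dots\wedge e_k\|_v}
 {\|e_1\wedge\dots\wedge e_l\|_v\,\|Te_{l+1}\wedge\dots\wedge Te_k\|_v}
\]
does not depend on this basis. We may take the basis orthogonal (for finite
$v$ see \cite[Chapter II, \S1]{Wei74}), and then Hadamard's inequality
shows that the ratio is at least $1$. Now use an $F$-rational basis and sum
over $v$.
\end{proof}

Fix a $K$-admissible family of radii. Let $A=\sum_ce_c\,c$ be a divisor
with $0\le A\le D$, of degree $d\ge2g+1$, and put
\[
 I=\{(c,m):1\le m\le e_c\},\qquad W=H^0(X,\OO(A))/F .
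\]
By the Riemann--Roch theorem $\dim W=d-g$. Let $J$ be a nonempty set of
pairs $(c,m)$ with $1\le m\le Kw_c$. Each element of $J$ defines a linear
form $a_{c,m}$ on $W$. Let $\rho$ be the rank of these forms, and let $\nu$
be the number of $\rho$-element subsets of $J$ whose forms are linearly
independent. Put
\[
 \alpha=\max_{(c,m)\in I}\left(\frac{\log m}2+\frac{\Lambda_cm}{w_c}\right),
 \qquad
 \beta=\min_{(c,m)\in J}\left(\frac{\log m}2-\frac{\Lambda_cm}{w_c}\right).
\]

\begin{prop}\label{prop:key}
We have $\rho(\beta-\alpha)+\frac12\log\nu\le g(\alpha+1)$.
\end{prop}

\begin{proof}
Let $\epsilon_v(m)$ be $\sqrt m$ for infinite $v$ and $1$ for finite $v$.
Give $I$ and $J$ the weights
\[
 \mu_v(c,m)=\epsilon_v(m)\,r_{c,v}^{-m},\qquad
 \mu'_v(c,m)=\epsilon_v(m)\,r_{c,v}^{m}
\]
respectively. Then $\alpha=\max_I\mu(i)$ and $\beta=\min_J\mu'(i)$. Put
$\Sigma=\sum_{i\in I}\mu(i)$. We regard $W$ as a subspace of $F^I$ by taking
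principal parts.

Since $d>2g-2$, the map $b:\Omega\otimes F\to F^I$ sending $\omega$ to
$(b_{c,m}(\omega))$ is injective. By the residue theorem its image
annihilates $W$, and by counting dimensions $W$ is the whole annihilator. By
Lemma \ref{lem:diff} and admissibility, $b$ does not increase norms when
$I$ carries the weights $1/\mu$. So Hadamard's inequality and
\eqref{eq:bost} show that the image has height at most $g$. Lemma
\ref{lem:height}(2) gives
\[
 h_\mu(W)\le\Sigma+g .
\]

By Lemma \ref{lem:area} and admissibility, the map $T:W\to F^J$ sending $u$
to $(a_{c,m}(u))$ does not increase norms. Its kernel has codimension
$g+\rho$ in $F^I$. Its image has dimension $\rho$ and has exactly $\nu$
nonzero Pl\"ucker coordinates. By Lemma \ref{lem:height}(3) and (1),
\[
 h_\mu(W)\ge\bigl(\Sigma-(g+\rho)\alpha\bigr)
 +\bigl(\tfrac12\log\nu+\rho\beta\bigr).
\]
The two bounds together prove the claim.
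\end{proof}

\section{Subgroups with slowly growing denominators}\label{sec:growth}

We apply Proposition \ref{prop:key} twice. The term $\log\nu$ bounds the
number of cusps, and the term $\beta-\alpha$ bounds their widths. We keep a
$K$-admissible family of radii, fix $\Lambda\ge2\pi$, and let $S$ be a set
of cusps with $\Lambda_c\le\Lambda$ for all $c\in S$.

\begin{lemma}\label{lem:cusps}
We have $|S|\le(g+1)e^{7\Lambda}$.
\end{lemma}

\begin{proof}
We may assume that $L=|S|-8g-1$ is positive. Let $A$ be the sum of $2g+1$
distinct cusps of $S$, and let $J$ consist of the pairs $(c,1)$ for the
other cusps of $S$. If $u\in H^0(X,\OO(A))$ is not constant, then $du$ has
at most $2g-2+2(2g+1)=6g$ zeros. So at least $L$ of the forms indexed by
$J$ are nonzero at $u$. It follows that $\rho=\dim W=g+1$. It also follows
that an independent family of fewer than $\rho$ of these forms can be
enlarged in at least $L$ ways, whence
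$\nu\ge L^\rho/\rho!\ge(L/\rho)^\rho$.

Since $\alpha\le\Lambda$ and $\beta\ge-\Lambda$, Proposition \ref{prop:key}
gives
\[
 \frac\rho2\log\frac L\rho\le2\Lambda\rho+g(\Lambda+1)\le\rho(3\Lambda+1).
\]
Thus $|S|\le(g+1)(8+e^{6\Lambda+2})\le(g+1)e^{7\Lambda}$.
\end{proof}

The next lemma limits the approximation of $j(q)$ by rational functions.

\begin{lemma}\label{lem:pade}
Let $k\ge8$ be an integer, and let $B,B'\in\CC[q]$ have degree at most $3k$.
If $jB-B'=O(q^{2k^2-1})$, then $B=B'=0$.
\end{lemma}

\begin{proof}
The hypothesis says that $E_4^3B-\Delta B'=O(q^{2k^2})$. This is a linear
system over $\QQ$. If it has a nonzero solution, it has one in $\ZZ[q]$
which is nonzero modulo $2$. We have $E_4\equiv1$ modulo $2$, and Jacobi's
formula for $\eta^3$ gives
\[
 \Delta\equiv\eta(8\tau)^3\equiv\sum_{l>0\text{ odd}}q^{l^2}\pmod2 .
\]
So $B\equiv\Delta B'$ modulo $(2,q^{2k^2})$, and in particular
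$B'\not\equiv0$ modulo $2$. Let $q^e$ be the lowest term of $B'$ modulo $2$.
Let $l$ be the least odd integer greater than $3k/4+1$, so that
$l^2-(l-2)^2>3k$. Then the coefficient of $q^{l^2+e}$ is odd in $\Delta B'$
and zero in $B$. But $l\le3k/4+3\le9k/8$, so $l^2+e\le81k^2/64+3k<2k^2$.
This is a contradiction.
\end{proof}

\begin{prop}\label{prop:index}
Let $0<\theta\le1$, $k=\lceil8/\theta\rceil$ and $K=2k^2$. Suppose that the
radii are $K$-admissible and that $\sum_{c\in S}w_c\ge\theta n$. Then
\[
 n\le Ge^{350\Lambda/\theta^2},\qquad\text{where } G=(g+2)\log(g+2).
\]
\end{prop}

\begin{proof}
Put $s=\sum_{c\in S}w_c$ and $N=\lceil e^{2K\Lambda}\rceil$. It is enough to
show that
\begin{equation}\label{eq:goal}
 s<4NGe^{7\Lambda}.
\end{equation}
Indeed, this gives $n\le s/\theta\le kGe^{(4k^2+7)\Lambda}$, and
$4k^2+k+7\le350/\theta^2$ because $8\le k\le9/\theta$. So assume that
\eqref{eq:goal} fails.

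\emph{Step 1: many functions with a long gap.} Let $w$ be the least integer
such that $S^-=\{c\in S:w_c\le w\}$ has total width at least $s/2$. Then
$S^+=\{c\in S:w_c\ge w\}$ also has total width at least $s/2$. Take
\[
 A=\sum_{c\in S^-}\left\lfloor\frac{w_c}N\right\rfloor c,\qquad
 J=\left\{(c,m):c\in S^+,\ \frac2N<\frac m{w_c}\le K\right\}.
\]
Since $g+1\le G$, Lemma \ref{lem:cusps} gives $|S|\le s/(4N)$. So the degree
$d$ of $A$ satisfies
\begin{equation}\label{eq:d}
 200\,G\le\frac s{4N}\le d\le\frac sN .
\end{equation}
For $(c,m)\in I$ we have $m\le w_c/N\le w/N$ and $m\le d$. Hence
\[
 \alpha\le\frac12\log\min\left(\frac wN,\,d\right)+\frac\Lambda N .
\]
For $(c,m)\in J$ and $x=m/w_c$ we have
\[
 \frac{\log m}2-\Lambda_cx\ge\frac12\log\frac wN+\psi(x),\qquad
 \psi(x)=\frac12\log(Nx)-\Lambda x .
\]
The function $\psi$ is concave, $\psi(2/N)=\frac12\log2-2\Lambda/N$, and
$\psi(K)\ge\frac12\log K$ by the choice of $N$. As $\Lambda/N<10^{-3}$, we
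obtain
\[
 \beta-\alpha\ge\frac12\log2-\frac{3\Lambda}N\ge\frac13 .
\]
Proposition \ref{prop:key} now gives $\rho\le3g(\alpha+1)\le g(4+2\log d)$.
The function $(5+2\log d)/d$ is decreasing, and $\log G\le2\log(g+2)$. So by
\eqref{eq:d},
\[
 \frac{g+\rho}d\le\frac{g\,(5+2\log(200G))}{200G}
 \le\frac{16+4\log(g+2)}{200\log(g+2)}<\frac14 .
\]
Let $V\subset H^0(X,\OO(A))$ be the common kernel of the forms indexed by
$J$. We have shown that $\dim V\ge3d/4+1$. At a cusp of $S^+$, the exponents
of $q$ occurring in an element of $V$ all lie in
$[-1/N,2/N]\cup(K,\infty)$.

\emph{Step 2: $j$ is a quotient of two functions with a gap.} Let $P$ be the
span of the products of $kN$ elements of $V$. The orders at a fixed cusp of
the nonzero elements of $V$ take $\dim V$ values. The sums of $kN$ such
orders take at least $kN(\dim V-1)+1$ values, so
\[
 \dim P\ge\tfrac34kNd+1 .
\]
Both $P$ and $jP$ lie in $H^0(X,\OO(kNA+D))$, whose dimension is at most
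$kNd+n+1$. By \eqref{eq:d} we have $kNd\ge ks/4\ge2n$, and therefore
$2\dim P>kNd+n+1$. So there are nonzero $u,u'\in P$ with $u'=ju$. At a cusp
of $S^+$, the exponents of $q$ in $u$ and $u'$ lie in
$[-k,2k]\cup(K-k,\infty)$.

\emph{Step 3: $u$ has too many zeros.} Fix $c\in S^+$ and
$y\in w_c^{-1}\ZZ$ with $-k\le y<1-k$. In the expansions of $u$ and $u'$ at
$c$, collect the terms whose exponents lie in $(y+\ZZ)\cap[-k,2k]$. They
form $q^yB(q)$ and $q^yB'(q)$, with polynomials $B,B'$ of degree at most
$3k$. The exponents of $j$ are integers $\ge-1$. So $u'=ju$ implies that
$jB-B'$ has order greater than $K-k-1-y$, and hence greater than $K-2$. By
Lemma \ref{lem:pade}, $B=0$.

This holds for every $y$, so $u$ vanishes at each $c\in S^+$ to order
greater than $(K-k)w_c$. Thus $u$ has more than $(K-k)s/2\ge ks$ zeros. But
by \eqref{eq:d} it has at most $kNd\le ks$ poles. This contradiction proves
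\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary
\ref{cor:finite}]
Use the radii defined before Lemma \ref{lem:radius}, and let $S$ be the set
of cusps with $\delta_c(\G)\le\delta_0$. A cusp $c$ accounts for $w_c$
cosets. So by Lemma \ref{lem:radius} the set $S$ has total width at least
$\theta n$. Apply Proposition \ref{prop:index} with
$\Lambda=\delta_0+2\pi$. The corollary is the case $\theta=1$,
$\delta_0=\log M$.
\end{proof}

Let us check the example of the introduction. The stabilizer of
$\lambda^{1/N}$ has index $N$ in $\G(2)$ and function field
$\CC(\lambda^{1/N})$. At every cusp $\lambda$ is a monomial times $1+y$ with
$y\in q^{1/2}\ZZ[[q^{1/2}]]$. Since $(1+y)^{1/N}\in\ZZ[[y/N^2]]$, we may take
$M=N^4$.

\begin{proof}[Proof of Corollary \ref{cor:char}]
The covering $X_\G\to X_{\G^0}$ is unramified, so $\G$ has genus one. Its
function field is generated by $f$ and by modular functions for $\G^0$. The
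latter have bounded denominators, so $\delta_\infty(\G)=\delta(f)$ by Lemma
\ref{lem:radius}. The group $\G^0/\G$ preserves the ring of modular
functions for $\G$ and permutes transitively the cusps above $\infty$. These
cusps therefore all have the same $\delta_c(\G)$, and their total width is
at least $N=n/n_0$. Proposition \ref{prop:index} with $\theta=1/n_0$ gives
\[
 n_0N\le3\log3\cdot\exp\bigl(350\,n_0^2(\delta(f)+2\pi)\bigr).
\]
A subgroup of genus one has index $n_0\ge6>3\log3$, and the claim follows.
\end{proof}

\section{A finite criterion for congruence subgroups}

\begin{lemma}\label{lem:128}
If $\G$ satisfies \textup{(INT$_{128}$)}, then
$n\le e^{700\pi}(g+2)\log(g+2)$.
\end{lemma}

\begin{proof}
Take $r_{c,v}=1$ at all finite places. The elements of $H^0(X,\OO(D))/F$
with integral principal parts form a lattice. Its completion at $v$ consists
of all elements over $F_v$ with $v$-integral principal parts. So condition
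(a) gives \eqref{eq:area} for $m\le128\,w_c$, and condition (b) gives
\eqref{eq:diff} for $m\le w_c$. The family is therefore $128$-admissible,
with $\Lambda_c=2\pi$ for all $c$. Apply Proposition \ref{prop:index} with
$\theta=1$, so that $k=8$ and $K=128$.
\end{proof}

\begin{lemma}\label{lem:allK}
A subgroup is congruence if and only if it satisfies \textup{(INT$_K$)} for
every $K$.
\end{lemma}

\begin{proof}
If $\G$ is congruence, its modular functions have bounded denominators at
every cusp. The radii of Lemma \ref{lem:radius} are then equal to $1$ at all
finite places, and Lemmas \ref{lem:area} and \ref{lem:diff} give (a) and
(b).

Conversely, suppose that (a) holds for every $K$. Every element of
$H^0(X,\OO(D))$ has a nonzero multiple with integral principal parts, so it
has bounded denominators. By (UBD) it is congruence. The genus formula gives
$g\le n/12+1/2$, hence $n\ge2g+1$ and $D$ is very ample. So a basis of
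$H^0(X,\OO(D))$ generates the function field of $X$. The group $\G$ is the
intersection of the stabilizers of these finitely many functions, and is
therefore congruence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
By Lemma \ref{lem:128}, only finitely many subgroups of genus $g$ satisfy
(INT$_{128}$). By Lemma \ref{lem:allK}, each noncongruence group among them
fails (INT$_K$) for some $K$. Let $K(g)$ be the maximum of $128$ and these
finitely many values. Then every subgroup of genus $g$ satisfying
(INT$_{K(g)}$) is congruence. The converse is part of Lemma \ref{lem:allK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Take $K_0=K(0)+1$, and suppose that all the $t_c$ are integral up to
$q^{K_0}$ at all cusps. For $1\le m\le w_c$ the function $t_c^m$ is then
integral up to $q^{K(0)}$ at all cusps. Its only pole is at $c$, with
leading term $z_c^{-m}$. Let $u$ be a function as in (a), with integral
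principal parts. Removing its poles one at a time, we write $u$ as a
constant plus a combination of these $t_c^m$ with algebraic integer
coefficients. So (a) holds with $K=K(0)$. Condition (b) is empty, and $\G$
is congruence by Theorem \ref{thm:main2}.

Conversely, let $\G$ be congruence. By Lemma \ref{lem:allK} the nonconstant
coefficients of $t_c$ are integral at all cusps. Let $b$ be its constant
term at a cusp $c'\ne c$. If $|b|_v>1$ at a finite place $v$, then the
Newton polygon of $t_c-b$ at $c$ shows that it has a zero with
$0<|z_c|_v<1$. This gives a zero of $t_c-b$ on $X$ which is not a cusp. But
$t_c-b$ has degree one and vanishes at $c'$. Hence $b$ is integral too.
\end{proof}

\section{Appendix}

We prove \eqref{eq:discs} at a finite place $v$, for the radii of Lemma
\ref{lem:radius}. For $z\in\CC_v$ with $0<|z|_v<r_{c,v}$, the homomorphism
$u\mapsto u_c(z)$ from $\RR$ to $\CC_v$ defines a point
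$\phi_c(z)\in X(\CC_v)$ which is not a cusp. We put $\phi_c(0)=c$.

\begin{prop}
Each $\phi_c$ is a local analytic isomorphism. If
$\phi_c(z)=\phi_{c'}(z')$, then $c=c'$ and $z=z'$.
\end{prop}

\begin{proof}
The series $1/j(q)\in q+q^2\ZZ[[q]]$ is an analytic automorphism of the open
unit disc, and $j\circ\phi_c$ is obtained from $j(q)$ by substituting
$q=z^{w_c}$. Moreover $X\to\PP^1$ is \'etale over $1<|j|_v<\infty$. So
$\phi_c$ is a local isomorphism away from $0$. It is one at $0$ because
$z_c$ is a parameter at $c$.

Suppose that $\phi_c(z)=\phi_{c'}(z')$. We may assume that $z,z'\ne0$. Write
$w=w_c$ and $w'=w_{c'}$. Comparing the values of $j$ gives $z^w=(z')^{w'}$.
Choose $y_0$ with $y_0^{w'}=z$. Then $z'=\zeta y_0^w$ with $\zeta^{w'}=1$.
The two maps
\[
 y\mapsto\phi_c(y^{w'}),\qquad y\mapsto\phi_{c'}(\zeta y^w),
 \qquad 0<|y|_v\le|y_0|_v,
\]
have the same composite with $j$, and they agree at $y_0$. By \'etaleness
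they agree near $y_0$. A nonzero Laurent series with finite principal part
which converges on $0<|y|_v\le|y_0|_v$ has only finitely many zeros there.
Therefore $u_c(y^{w'})=u_{c'}(\zeta y^w)$ as formal series for all
$u\in\RR$, and hence for all $u\in F(X)$. So $c$ and $c'$ define the same
place of $F(X)$, that is, $c=c'$ and $w=w'$. Taking for $u$ a function with
a simple zero at $c$ gives $\zeta=1$, and so $z=z'$.
\end{proof}

\end{document}
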